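# Directed Single-Source Connectivity in Subquadratic Time, and a Tight Combinatorial Bound for All-Pairs Max-Flow

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask how much can be saved by computing many maximum flows in one directed graph together. Even for a single source and unit capacities, the best known method for sparse graphs treats each sink separately, in $m^{2+o(1)}$ time. We give the first truly subquadratic algorithm. It computes the exact edge or vertex connectivity from the source to all vertices in $O(m^{1.977})$ time. For every fixed $\varepsilon>0$, we also compute $(1+\varepsilon)$-approximations in $O(m^{1.556})$ time.

Both bounds follow from one theorem. For every fixed $\delta>0$, connectivities up to $k$ can be $(1+\varepsilon)$-approximated in $m^{1+\delta}k^{\omega-1}\varepsilon^{-O(1/\delta)}$ time. This essentially matches the bound for acyclic graphs [Cheung, Lau and Leung, 2013]. It improves the $n^{o(1)}$-approximation in $m^{1+o(1)}k^{\omega}$ time of [Haeupler, Jiang and Saranurak, 2026].

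With general capacities, we show that combinatorial algorithms can save nothing. Under the combinatorial Clique hypothesis, All-Pairs Max-Flow requires $(n^2m)^{1-o(1)}$ time at every density, in all three hard capacitated variants. This resolves an open problem of [Trabelsi, SODA 2025].

## 1 Introduction

One maximum flow in a graph with $n$ vertices and $m$ edges takes $m^{1+o(1)}$ time [CKL+22, BCK+23]. Repeating this computation solves **Single-Source Max-Flow** (one source, all sinks) in $nm^{1+o(1)}$ time, and **All-Pairs Max-Flow** in $n^2m^{1+o(1)}$ time. In undirected graphs with edge capacities the repetition is unnecessary, because a Gomory–Hu tree can be built in almost-linear time [ALPS23]. Following Trabelsi [Tra25], we call the remaining settings the *hard variants*. They comprise directed graphs and graphs with node capacities.

For directed graphs with unit capacities, the main tool has been network coding. Cheung, Lau and Leung [CLL13] solve the all-pairs problem in $\tilde O(m^\omega)$ time, where $\omega$ is the matrix multiplication exponent. Akmal and Jin [AJ23] compute all values up to $k$ in $\tilde O((kn)^\omega)$ time. Neither bound beats the naive single-source algorithm on sparse graphs. In a directed *acyclic* graph (DAG), however, the method of [CLL13] finds all single-source values up to $k$ in $\tilde O(mk^{\omega-1})$ time.

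> **Q1:** *Can the flows out of one source share their work in a directed graph that has cycles?*

The closest earlier result is due to Haeupler, Jiang and Saranurak [HJS26]. They reduce general graphs to DAGs and obtain an $n^{o(1)}$-approximation of the values up to $k$ in $m^{1+o(1)}k^\omega$ time. For exact values, they note that the best known algorithm still handles every sink separately.

With general capacities, the question is instead whether the naive approach is optimal. Two conditional lower bounds are known for the all-pairs problem. One is $n^{3-o(1)}$ [KT18, AKT20]. The other is $m^{2-o(1)}$, against *combinatorial* algorithms, meaning those that avoid fast matrix multiplication [AGI+19, HLSW23]. These bounds meet $n^2m$ only at the two extreme densities. At $m=n^{1.5}$ they give $n^3$, against an upper bound of $n^{3.5+o(1)}$. The following is Open Problem 2 of [Tra25].

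> **Q2:** *Do combinatorial algorithms for All-Pairs Max-Flow need $n^2m^{1-o(1)}$ time at every density?*

We answer both questions affirmatively (see Table 1).

### 1.1 A New Algorithm for Directed Graphs with Unit Capacities

Let $\lambda(s,t)$ be the maximum number of edge-disjoint paths from $s$ to $t$. Our algorithms are Monte Carlo and are correct with high probability.

**Theorem 1.1.** *Fix $\delta>0$. Given a directed multigraph with $m$ edges, a source $s$, an integer $k\ge1$ and $\varepsilon\in(0,1]$, one can compute a $(1+\varepsilon)$-approximation of $\min\{k,\lambda(s,t)\}$ for all $t\neq s$ in time*
$$O\big(m^{1+\delta}\,k^{\omega-1}\,\varepsilon^{-O(1/\delta)}\big).$$
*The exact values can be computed in $O(m^{1+\delta}k^{O(1/\delta)})$ time.*

Because the dependence on $k$ is polynomial, the bound on the values can be removed.

**Theorem 1.2.** *Given a directed multigraph with $m$ edges and a source $s$, the values $\lambda(s,t)$ for all $t\ne s$ can be computed:*

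1. *exactly, in $O(m^{1.977})$ time, or in $O(m^{1.989})$ time by a combinatorial algorithm;*
2. *within a factor $1+\varepsilon$, in $O(m^{2-1/\omega+\delta}\varepsilon^{-O(1/\delta)})$ time for every fixed $\delta>0$.*

With the recent bound $\omega\le 9/4$ [Ope26], the exponent in item 2 is below $1.556$. Item 2 then beats the naive approach whenever $m\le n^{1.79}$, and item 1 does so whenever $m\le n^{1.02}$.

Both theorems extend to vertex connectivity by splitting vertices. Theorem 1.1 also extends to integer capacities, by truncating them at $k$ and using parallel edges. This changes $k^{\omega-1}$ to $k^{\omega}$, which essentially gives the running time of [HJS26] with ratio $1+\varepsilon$ in place of $n^{o(1)}$.

| Problem | Previous | This paper |
|---|---|---|
| Single-source, unit capacities, exact | $nm^{1+o(1)}$ | $m^{1.977}$ |
| Single-source, unit capacities, ratio $1+\varepsilon$ | $nm^{1+o(1)}$ | $m^{2-1/\omega+\delta}$ |
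| Same, values up to $k$, approximate | $m^{1+o(1)}k^\omega$, ratio $n^{o(1)}$ | $m^{1+\delta}k^{\omega-1}$, ratio $1+\varepsilon$ |
| All-pairs, general capacities, combinatorial lower bound | $n^3+m^2$ | $n^2m$ |

*Table 1: Bounds for directed graphs, with fixed $\varepsilon,\delta>0$. The lower bounds are conditional and omit subpolynomial factors.*

### 1.2 Other Results

The *combinatorial Clique hypothesis* (see [ABV15]) says that for all fixed $K\ge3$ and $\eta>0$, no combinatorial algorithm detects a $K$-clique in an $N$-vertex graph in $O(N^{K-\eta})$ time.

**Theorem 1.3.** *Assume this hypothesis, and fix $\mu\in[1,2]$ and $\varepsilon>0$. No combinatorial algorithm solves All-Pairs Max-Flow in $O((n^2m)^{1-\varepsilon})$ time on graphs with $m=\Theta(n^\mu)$ edges and polynomially bounded capacities. This holds for directed graphs with edge capacities, directed graphs with node capacities, and undirected graphs with node capacities.*

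It follows that combinatorial single-source algorithms need $(nm)^{1-o(1)}$ time with general capacities. Theorem 1.2 therefore separates unit capacities from general ones.

Open Problem 3 of [Tra25] asks for a combinatorial $m^{2+o(1)}$-time all-pairs algorithm for directed unit capacities. We do not settle it in full. Running Theorem 1.1 from every source gives $O(m^{2+\delta})$ time when all degrees are $m^{o(1)}$.

### 1.3 Technical Overview

**High-level ideas in [CLL13] and [HJS26].** Network coding sends vectors out of $s$ and mixes them randomly at every vertex. The rank of the vectors received by $t$ is $\lambda(s,t)$. In a DAG the vectors are computed in topological order, whereas cycles turn the computation into a large linear system.

The reduction in [HJS26] replaces the graph by a DAG that contains several copies of each edge. It uses an expander hierarchy, in which added vertices simulate the routing inside expanders. The copies and the added vertices both inflate cuts, by a total factor of $n^{o(1)}$.

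**Removing the loss at one level.** Suppose a set $F$ of *terminal* edges is well connected, so that every small cut has few terminals on one of its sides. Attach a *router* vertex to the terminals by edges of capacity $1/D$. For large $D$ this barely changes small cuts. A path that meets many terminals can now leak into the router at its first $D$ terminals and return at its last $D$. This way of shortening paths follows [BBST24].

Next, unroll the graph in time, letting each terminal edge advance the clock by one step. Split every path into $h\gg D$ equal parts and start them at consecutive times. This is a temporally repeated flow [FF58], and similar unrolling is classical in network coding [ACLY00]. We need only about $h+D$ time slots, each with a $1/h$ share of the capacity. Cuts grow by a factor of about $1+D/h$, and no cycle passes through $F$ any more.

**The barrier, and how to overcome it.** The cycles that avoid $F$ must be handled recursively, and each level multiplies the size by $h$. An expander hierarchy may have logarithmically many levels, each of which only halves the components. The resulting blow-up is far too large.

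We need one level to shrink components by a polynomial factor $R$. This involves about $R$ well-connected sets at once. Our key observation concerns any two of these sets:

- If they are joined by many paths in both directions, they can share a router.
- Otherwise a small cut separates them, and we call its edges *pivots*.

We do not unroll the pivots at all. They do create cycles, but they change the linear system only by a low-rank term, which the Woodbury identity handles exactly. As a result, a constant number of levels suffices.

### 1.4 Preliminaries

Graphs are directed multigraphs with no loops or isolated vertices, unless stated otherwise. A *component* is a strongly connected component. We write $\deg(v)$ for the in-degree plus the out-degree of $v$ in the input graph $G=(V,E)$.

For $T\subseteq V$, let $\partial T$ be the set of edges leaving $T$, and let $\partial_CT$ be those among them that belong to a subgraph $C$. For an edge set $B$, let $B(T)$ be the number of edges of $B$ whose tail is in $T$. High probability means $1-m^{-c}$ for any desired constant $c$. We may assume $k\le m$.

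In the proofs, $\omega$ is any constant such that $a\times a$ matrices over a prime field can be multiplied in $O(a^\omega)$ operations. Inverses and ranks then cost the same, up to logarithmic factors. One may take $3$, or $2.372$ [ADV+25], or any constant above $9/4$ [Ope26].

We use three known tools.

- **Maximum flow** [BCK+23]. With polynomially bounded integer capacities, a maximum flow and a minimum cut can be found in almost-linear time.
- **Cut-matching game** [KRV09]. Let $p\le m$ be even. A randomized player proposes $J=O(\log^3m)$ bisections of a $p$-element set, each in $\tilde O(p)$ time. After each proposal it receives an arbitrary perfect matching across the bisection. With high probability, every set $U$ with $|U|\le p/2$ is left by at least $|U|/2$ matching edges in total. (This is $O(\log m)$ independent copies of the original game.)
- **Directed expander decomposition** [BPS20, HKPW23]. Consider a digraph with $M=\tilde O(m)$ arcs, and let $\eta\ge1/\operatorname{polylog}m$. In $M\cdot m^{o(1)}$ time one can delete at most $\eta M$ arcs so that every remaining component $B$ is a $\phi$-expander, where $\phi=m^{-o(1)}$. In particular, every $U\subseteq B$ has at least $\phi\min\{|U|,|B\setminus U|\}$ arcs to $B\setminus U$.

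## 2 Reducing Directed Graphs to Almost-Acyclic Networks

Suppose the arcs of a multigraph $H$ have *ranks* in $\{0,\dots,r\}$, and let $H_\rho$ consist of the arcs of rank at most $\rho$. We call $H$ **$(r,\kappa)$-acyclic** if $H_0$ is acyclic and, for every $\rho\ge1$, each component of $H_\rho$ contains at most $\kappa$ arcs of rank $\rho$.

Throughout Sections 2 and 3, $L\ge1$ is a fixed integer.

**Theorem 2.1.** *Given $G$, $k$ and $\varepsilon\in[1/(m+1),1]$, there are integers*
$$N=m^{o(1)}\varepsilon^{-(2L+1)},\qquad k\le z\le k\,m^{2/(L+2)+o(1)}$$
*for which the following holds. In $m^{1+o(1)}(z+N)$ time one can build an $(L+1,zN)$-acyclic multigraph $H$ with $O(Nm)$ nodes and arcs. It has nodes $v^{\rm in},v^{\rm out}$ for each $v\in V$. With high probability, for all $s\ne t$:*

1. *$\lambda_H(s^{\rm in},t^{\rm out})\ge N\lambda(s,t)$;*
2. *if $\lambda(s,t)\le k$, then $\lambda_H(s^{\rm in},t^{\rm out})\le(1+\varepsilon)N\lambda(s,t)$.*

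The proof uses the following decomposition, which we establish in Section 2.1.

**Lemma 2.2.** *There are $\beta=m^{o(1)}$ and $z$ as above such that, in $m^{1+o(1)}z$ time and with high probability, one can compute edge sets $E=E_0\supseteq E_1\supseteq\dots\supseteq E_{2L+1}$ with the properties below. Write $G_j=(V,E_j)$. For $j\le 2L$ and a component $K$ of $G_j$, let $F_{j,K}$ be the set of edges of $E_j\setminus E_{j+1}$ with both ends in $K$.*

- **(D1)** *$G_{2L+1}$ is acyclic.*
- **(D2)** *For even $j$, we have $|F_{j,K}|\le z$. These edges are the pivots.*
- **(D3)** *For odd $j$, the edges of $F_{j,K}$ are the terminals. Every $T\subseteq V$ with $|\partial T|\le k$ satisfies*
$$\sum_{j\text{ odd}}\ \sum_K\min\{F_{j,K}(T),\,F_{j,K}(V\setminus T)\}\le\beta\,|\partial T|.$$

**Proof of Theorem 2.1.** Set
$$D=\lceil4\beta/\varepsilon\rceil,\qquad h=\lceil4L(D+1)/\varepsilon\rceil,\qquad \gamma=\frac{h+D+1}{h},\qquad N=Dh^L.$$
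Then $\gamma^L\le e^{\varepsilon/4}$.

**Construction.** For each $j$ and each union $U$ of components of $G_j$, we define a capacitated network $\mathcal H_j(U)$. It has an *entry* $v^{\rm in}$ and an *exit* $v^{\rm out}$ for each $v\in U$.

1. *Several components.* Take the disjoint union of the networks $\mathcal H_j(K)$ over the components $K\subseteq U$. For each edge $(u,v)$ of $G_j[U]$ between different components, add an arc $u^{\rm out}\to v^{\rm in}$ of capacity $1$.

2. *One component, $j=2L+1$.* By (D1) the component is a single vertex $v$. The network is one node, $v^{\rm in}=v^{\rm out}$.

3. *One component $K$, $j$ even.* Take $\mathcal H_{j+1}(K)$. For each pivot $(u,v)\in F_{j,K}$, add an arc $u^{\rm out}\to v^{\rm in}$ of capacity $1$.

4. *One component $K$, $j<2L+1$ odd.* Take $h+D+1$ copies of $\mathcal H_{j+1}(K)$, called *slots*, and divide all their capacities by $h$. Write $v^{\rm in}_i,v^{\rm out}_i$ for the entry and exit of $v$ in slot $i$.
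   - For each $i\le h+D$, add a node $r_i$.
   - For each terminal $(u,v)\in F_{j,K}$ and each $i\le h+D$, add an arc $u^{\rm out}_i\to v^{\rm in}_{i+1}$ of capacity $1/h$. Also add arcs $u_i^{\rm out}\to r_i$ and $r_i\to u^{\rm in}_{i+1}$, each of capacity $1/(Dh)$.
   - For each $v\in K$, create a new entry $v^{\rm in}$ and a new exit $v^{\rm out}$. For every slot $i$, add *link arcs* $v^{\rm in}\to v_i^{\rm in}$ and $v_i^{\rm out}\to v^{\rm out}$, each of capacity $\deg(v)/h$.

Let $\mathcal H=\mathcal H_0(V)$. Rule 4 is nested $L$ times, so all capacities are multiples of $1/N$. We obtain $H$ by replacing each arc of capacity $c$ by $cN$ parallel arcs.

**Size.** Let $G^+$ be $G$ with one additional *router* $r_{j,K}$ for each odd $j<2L+1$ and each component $K$ of $G_j$. For every $f\in F_{j,K}$, join the tail of $f$ to $r_{j,K}$ by one edge of capacity $1/D$ in each direction.

Every node of $\mathcal H$ is a copy of a vertex of $G^+$. A link arc joins two copies of the same vertex, and every other arc is a copy of an edge of $G^+$. One application of rule 4 multiplies the total capacity of the copies of an edge by at most $\gamma$. Hence:

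> (∗) The copies of an edge of $G^+$ have total capacity at most $\gamma^L$ times the capacity of that edge.

In the same way, the link arcs of $v$ have total capacity at most $2L\gamma^L\deg(v)$. So $\mathcal H$ has total capacity $O(m)$, and $H$ has $O(Nm)$ arcs. It has $O(h^Ln)$ nodes, and it can be written down in time linear in its size.

**Ranks.** Give rank $L+1-j/2$ to the arcs created by rule 3 at index $j$. Give rank $0$ to all other arcs.

Consider a strongly connected subgraph of $H_\rho$ with at least one arc, and descend through the construction.

- Under rule 1, the subgraph lies in a single $\mathcal H_j(K)$.
- Under rule 4, it lies in a single slot. Indeed, the new entries have no incoming arcs, the new exits have no outgoing arcs, and the remaining added arcs only lead to later slots.
- Under rule 3 with rank above $\rho$, it uses no added arc, so it lies in $\mathcal H_{j+1}(K)$.

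For $\rho=0$ the descent ends at a single node, which is impossible. So $H_0$ is acyclic. For $\rho\ge1$ the descent reaches one copy of $\mathcal H_j(K)$ with $j=2(L+1-\rho)$. By (D2), this copy has at most $zN$ arcs of rank $\rho$ in $H$.

**Flows.** A *routing* is a finite family of weighted simple paths, where a single vertex counts as a path. We require total weight at most $1$ on each edge and at most $\deg(v)$ on each vertex $v$.

**Claim 2.3.** *For every routing in $G_j[U]$ there is a feasible flow in $\mathcal H_j(U)$ with the following supplies and demands. The supply at $v^{\rm in}$ is the weight of the paths that start at $v$. The demand at $v^{\rm out}$ is the weight of the paths that end at $v$.*

*Proof.* We use induction on the construction. Rule 2 is trivial. Under rules 1 and 3, cut the paths at the edges for which the rule adds arcs. The pieces form routings in the smaller graphs. Realize these by induction, and join the resulting flows along the added arcs.

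For rule 4, we first shorten the paths. Suppose a path of weight $x$ traverses the edges $f_1,\dots,f_a$ of $F_{j,K}$, in this order, and that $a>D$. Replace it by $D$ paths in $G^+$, each of weight $x/D$. The $i$-th new path follows the old path to the tail of $f_i$, moves through the router to the tail of $f_{a-D+i}$, and then follows the old path to its end.

The new paths are simple, and no load on a vertex or edge of $G$ increases. A router edge that belongs to a terminal $f$ carries at most a $1/D$ fraction of the old load on $f$. Its load is therefore at most $1/D$.

Say that a path *advances* when it traverses an edge of $F_{j,K}$ or leaves the router. Every path now advances at most $D+1$ times. Send $h$ copies of each path, each with a $1/h$ share of its weight, starting in slots $1,\dots,h$. A copy moves to the next slot whenever it advances, so it ends by slot $h+D+1$.

Fix a vertex or edge on a path, and fix a slot. At most one of the $h$ copies uses that vertex or edge in that slot. Hence all arcs added by rule 4 respect their capacities. Moreover, the pieces inside each slot, with their weights multiplied by $h$, form a routing in $G_{j+1}[K]$. Realize them by induction and join the flows along the added arcs. ∎

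A family of $\lambda(s,t)$ edge-disjoint simple paths from $s$ to $t$ is a routing. Claim 2.3 therefore gives item 1.

**Cuts.** Let $T$ be the source side of a minimum $(s,t)$-cut, and suppose $|\partial T|=\lambda(s,t)\le k$. Extend $T$ to $G^+$ by placing each router $r_{j,K}$ on the side that holds most of the tails of $F_{j,K}$. By (D3), the router edges leaving the extended set have total capacity at most $\beta\lambda(s,t)/D$.

In $\mathcal H$, take all copies of the vertices in the extended set. This set contains $s^{\rm in}$ but not $t^{\rm out}$, and no link arc leaves it. By (∗), its cut capacity is at most
$$\gamma^L(1+\beta/D)\,\lambda(s,t)\le e^{\varepsilon/2}\lambda(s,t)\le(1+\varepsilon)\lambda(s,t).$$
This gives item 2. ∎

### 2.1 The Decomposition

We begin with a separator lemma. It is an almost-linear-time variant of the top-down construction of expanding separators in [PT07, HSW25]. The use of fake arcs follows [CGL+20].

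Call an edge set $B$ *$\alpha$-linked* in $C$ if every vertex set $T$ satisfies
$$\min\{B(T),B(V\setminus T)\}\le\alpha\,|\partial_CT|.$$

**Lemma 2.4.** *There is $\alpha=m^{o(1)}$ with the following property. Let $C$ be a strongly connected subgraph of $G$ with $m_C\ge1$ edges. In $m_C\cdot m^{o(1)}$ time and with high probability, one can find $O(\log m)$ disjoint edge sets, called batches, such that:*

- *each batch is $\alpha$-linked in $C$;*
- *after all batches are deleted, every component of $C$ has at most $m_C/2$ edges.*

*Proof.* We maintain a list of batches and a *pool* $P$ of further edges, initially $P=E(C)$. Let $F$ be the union of the pool and the batches. The invariant is that every component of $C-F$ has at most $m_C/2$ edges.

**Replacement.** Given a cut $S$ of $C$, let $S'$ be a side that contains the tails of at most $m_C/2$ edges. Remove from the pool all edges whose tail is in $S'$. Then add to the pool the edges of $\partial_CS$ that belong to no batch.

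This preserves the invariant. Every component of the new graph $C-F$ lies on one side of the cut. If it lies in $S'$, it has at most $m_C/2$ edges. Otherwise none of its edges was in the old $F$, so it is contained in an old component.

**One iteration.** If $|P|\le3$, make $P$ the last batch. It is $3$-linked because $C$ is strongly connected.

Otherwise, play the cut-matching game on the pool, setting one element aside if $|P|$ is odd. Let $p$ be the number of elements in play, and let $\sigma=1/(100J)$. For each proposed bisection $(A,A')$, compute two integral maximum flows in $C$, one from $A$ to $A'$ and one from $A'$ to $A$. Edges have unit capacity, and each element acts as a unit source or sink at its tail.

Suppose one of these flows, say the first, has value below $p/2-\sigma p$. Its minimum cut $S$ satisfies
$$|\partial_CS|+A(V\setminus S)+A'(S)<p/2-\sigma p.$$
Hence both $A(S)$ and $A'(V\setminus S)$ exceed $|\partial_CS|+\sigma p$. We perform a replacement with $S$, which shrinks the pool by more than $\sigma p$, and we end the iteration.

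If both flows are large, decompose them into paths to get two partial directed matchings. Complete each to a perfect matching using at most $\sigma p$ *fake* arcs. Give the first matching to the player.

If all $J$ rounds finish, the $2J$ matchings form an Eulerian digraph $W$ on the $p$ elements. With high probability, the guarantee of the game holds. Since $W$ is Eulerian, every set $U$ then has at least $\min\{|U|,p-|U|\}/4$ outgoing arcs in $W$.

There are at most $p/50$ fake arcs. Delete them, and apply the expander decomposition so that it deletes at most $p/50$ further arcs. Some remaining component $B$ has more than $p/3$ elements. Otherwise, a suffix of the topological order of the components would have between $p/3$ and $2p/3$ elements. This suffix would have at most $p/25$ outgoing arcs in $W$, whereas it must have at least $p/12$.

The arcs inside $B$ correspond to paths in $C$ with total congestion at most $2J$. Since $B$ is a $\phi$-expander, it is $(2J/\phi)$-linked in $C$. We move $B$ from the pool to a new batch.

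**Running time.** A new batch removes a constant fraction of the pool, and a replacement removes an $\Omega(\sigma)$ fraction. So the pool is empty after $\operatorname{polylog}m$ iterations, of which $O(\log m)$ create a batch. ∎

**Proof of Lemma 2.2.**

**Clusters.** The *clusters* of depth $0$ are the components of $G$ that contain an edge. Apply Lemma 2.4 to each cluster. Its *children* are the components that contain an edge after its batches are deleted. Continue recursively.

The depth is $O(\log m)$, and clusters of equal depth are disjoint. So this step takes $m^{1+o(1)}$ time. All batches are pairwise disjoint.

Given a set $T$, define the *side* of a batch to be whichever of $T$ and $V\setminus T$ contains more of its tails, breaking ties arbitrarily. Call the edges of the batch with tails on the other side *strays*. A batch of a cluster $C$ has at most $\alpha|\partial_CT|$ strays. Each edge belongs to $O(\log m)$ clusters, and each cluster has $O(\log m)$ batches. Therefore, for an integer $\beta=O(\alpha\log^2m)$,
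$$\text{the total number of strays is at most }\beta|\partial T|. \tag{1}$$

**Blocks.** Let $R=\lceil m^{1/(L+2)}\rceil$. For $0\le i\le L$, a *level-$i$ block* is a maximal cluster with at most $m/R^i$ edges. For $i<L$, a *level-$i$ batch* is a batch of a cluster whose number of edges lies in $(m/R^{i+1},m/R^i]$. Let $Q_i$ be the union of the level-$i$ batches.

By induction down the cluster tree, the level-$i$ blocks are exactly the components of $G-(Q_0\cup\dots\cup Q_{i-1})$ that contain an edge. At each depth, a level-$i$ block contains at most $R$ clusters with more than $m/R^{i+1}$ edges. So it contains at most $b=O(R\log^2m)$ level-$i$ batches.

**Pivots.** Let $\theta=(\beta+1)k+1$. Consider each $i<L$, each level-$i$ block $C$, and each ordered pair $(B,B')$ of distinct level-$i$ batches in $C$. Try to send $\theta$ units of flow in $C$ from $B$ to $B'$. As before, edges have unit capacity, and every member of $B$ or $B'$ is a unit source or sink at its tail.

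If the attempt fails, there is a cut with fewer than $\theta$ elements. Each element is an edge of $C$, a source in $B$, or a sink in $B'$. Add all the corresponding edges of $G$ to a set $Z_i$. Then $C-Z_i$ has no path from the tail of an edge in $B\setminus Z_i$ to the tail of an edge in $B'\setminus Z_i$.

Let $Z_L$ consist of all edges of the level-$L$ blocks. Each such block has at most $R^2$ edges. Define
$$E_{2i+1}=E_{2i}\setminus Z_i\quad(i\le L),\qquad E_{2i+2}=E_{2i+1}\setminus Q_i\quad(i<L),$$
and let $z=\max\{b^2\theta,R^2\}$. Using augmenting paths, all the attempts take $O(zm)$ time in total.

**Correctness.** Every component of $G_{2i}$ that contains an edge lies inside one level-$i$ block. This gives (D2). Taking $i=L$ also gives (D1).

For (D3), fix $T$ with $|\partial T|\le k$ and a component $K$ of $G_{2i+1}$ with $i<L$. Suppose $F_{2i+1,K}$ meets two batches $B$ and $B'$. Since $K$ is strongly connected and avoids $Z_i$, the attempts for $(B,B')$ and for $(B',B)$ both succeeded.

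We claim that $B$ and $B'$ have the same side. Suppose instead that the side of $B$ is $T$ and the side of $B'$ is $V\setminus T$. By (1), at most $\beta k$ of the $\theta$ edge-disjoint paths from $B$ to $B'$ start or end at a stray. The remaining paths number at least $k+1$, and each of them leaves $T$. This contradicts $|\partial T|\le k$.

So all batches that meet $F_{2i+1,K}$ have a common side. The term of this set in (D3) is therefore at most the number of strays it contains. The sets $F_{j,K}$ are disjoint, so (1) gives (D3). ∎

## 3 Single-Source Max-Flow for Unit Capacities

We prove a version of Theorem 1.1 with explicit exponents.

**Theorem 3.1.** *For every fixed $L\ge1$ and every $\varepsilon\in[1/(m+1),1]$, one can compute with high probability numbers $\tilde\lambda(t)$, for all $t\neq s$, such that*
$$\min\{k,\lambda(s,t)\}\le\tilde\lambda(t)\le(1+\varepsilon)\min\{k,\lambda(s,t)\}.$$
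*The running time is*
$$m^{1+o(1)}\big(k\,m^{2/(L+2)}\big)^{\omega-1}\varepsilon^{-(2L+1)\omega}.$$

The remaining ingredient extends the DAG algorithm of [CLL13] to almost-acyclic graphs. Bounding the dimension at each node is in the spirit of [AJ23].

**Lemma 3.2.** *Let $H$ be an $(r,\kappa)$-acyclic multigraph with $M$ arcs and given ranks, where $r=O(1)$ and $M,\kappa\le m^{O(1)}$. For any node $s$, the values $\min\{\kappa,\lambda_H(s,t)\}$ for all $t\neq s$ can be computed with high probability in $\tilde O(M\kappa^{\omega-1})$ time.*

**Proof of Theorem 3.1.** Build $H$ by Theorem 2.1. Apply Lemma 3.2 with source $s^{\rm in}$ and $\kappa=zN\ge kN$. Output
$$\tilde\lambda(t)=\min\{k,\ \lambda_H(s^{\rm in},t^{\rm out})/N\}.$$
The accuracy follows from Theorem 2.1. The running time is $m^{1+o(1)}N^\omega z^{\omega-1}$. ∎

**Proof of Theorem 1.1.** Choose $L=O(1/\delta)$ with $2(\omega-1)/(L+2)<\delta$. For exact values, and whenever a smaller $\varepsilon$ is requested, use $\varepsilon=1/(k+1)$ and round down. ∎

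**Proof of Theorem 1.2.** At most $m/k$ sinks have in-degree above $k$. We handle each by a separate maximum flow, in $m^{2+o(1)}/k$ total time. Every other sink has $\lambda(s,t)\le k$, so Theorem 3.1 applies to it. Taking $k=\lceil m^{1/\omega}\rceil$ gives item 2.

For item 1, take $\varepsilon=1/(k+1)$. The total time is then
$$m^{o(1)}\Big(m^2/k+m^{1+2(\omega-1)/(L+2)}\,k^{(2L+2)\omega-1}\Big).$$
With $\omega=2.372$, $L=3$ and $k=\lceil m^{0.0237}\rceil$, this is $O(m^{1.977})$. With $\omega=3$, $L=5$ and $k=\lceil m^{1/84}\rceil$, it is $O(m^{1.989})$. ∎

**Proof of Lemma 3.2.**

**The linear system.** We work over $\mathbb F_p$, where $p=m^{O(1)}$ is a sufficiently large prime. For each node $v$, let $d_v=\min\{\kappa,\deg_H(v)\}$. For each arc $e=(u,v)$, choose a uniformly random row vector $a_e\in\mathbb F_p^{1\times d_u}$ and column vector $b_e\in\mathbb F_p^{d_v\times1}$.

The unknowns are matrices $X_v\in\mathbb F_p^{d_v\times\kappa}$ that satisfy
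$$X_v=B_v+\sum_{e=(u,v)}b_ea_eX_u. \tag{2}$$
Here $B_s=[\,I_{d_s}\mid0\,]$, and $B_v=0$ for $v\neq s$. Write (2) as $(I-A)X=B$. The algorithm outputs $\operatorname{rank}X_t$ for each $t$.

**Correctness.** First regard the coefficients as indeterminates. For the system of any subgraph, the determinant is a polynomial of degree $O(M)$ with constant term $1$. So every such system is invertible over the field of rational functions.

Let $U$ be the sink side of a minimum $(s,t)$-cut, and let $A_U$ be the matrix of $H[U]$. Then $(I-A_U)X_U$ is a sum of $\lambda_H(s,t)$ matrices of rank at most one, with one term for each arc entering $U$. Hence
$$\operatorname{rank}X_t\le q:=\min\{\kappa,\lambda_H(s,t)\}.$$

Conversely, take $q$ arc-disjoint simple paths from $s$ to $t$. At most $d_v$ of them visit a node $v$, so we can assign them distinct coordinates at $v$. For an arc $e$ on one of the paths, set $a_e$ and $b_e$ to the unit vectors of that path's coordinates. Set all other coefficients to zero. Then $A$ is nilpotent, and $X_t$ has $q$ distinct unit vectors among its rows. So the generic rank of $X_t$ is exactly $q$.

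The minors of $\det(I-A)X_t$ are polynomials of degree $O(M\kappa)$. By the Schwartz–Zippel lemma, the random substitution preserves all these ranks with high probability. It also keeps the system of every component of every $H_\rho$ invertible.

**Solving the system.** Let $U$ be a union of components of $H_\rho$. We define a procedure $\mathrm{Solve}_\rho(U,B)$ that solves (2) on $H_\rho[U]$, for any right-hand side $B$ with $\kappa$ columns.

The procedure processes the components $K\subseteq U$ in topological order. For each one, it first adds to $B$ the terms $b_ea_eX_u$ of the arcs that arrive from earlier components. It remains to solve the system inside $K$.

If $\rho=0$, then $K$ is a single node and $X_K=B_K$. Otherwise, let $Z$ be the set of arcs of rank $\rho$ inside $K$, so $|Z|\le\kappa$. The matrix of $H_\rho[K]$ has the form $A'+PQ$. Here $A'$ is the matrix of $H_{\rho-1}[K]$, the columns of $P$ are the vectors $b_e$ for $e\in Z$, and the rows of $Q$ are the vectors $a_e$ for $e\in Z$, all padded with zeros. The Woodbury identity gives
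$$X_K=X'+Y(I-QY)^{-1}QX',$$
where
$$X'=(I-A')^{-1}B_K,\qquad Y=(I-A')^{-1}P.$$
The inverse exists because $\det(I-A'-PQ)=\det(I-A')\det(I-QY)$.

The matrices $Y$ and $(I-QY)^{-1}$ do not depend on $B$. We precompute them for all components, in increasing order of $\rho$, using one call to $\mathrm{Solve}_{\rho-1}$ per component. After that, $\mathrm{Solve}_\rho$ makes only one recursive call per component, the one that computes $X'$.

**Running time.** Suppose $\min\{x,y\}\le\kappa$. Splitting into square blocks, we can multiply an $x\times y$ matrix by a $y\times\kappa$ matrix in $O(\max\{x,y\}\kappa^{\omega-1})$ operations. So any set of arcs entering or leaving a node $v$ can be applied in $O(\deg_H(v)\kappa^{\omega-1})$ operations.

Let $\operatorname{vol}(K)=\sum_{v\in K}\deg_H(v)$. The matrix $Y$ has at most $\operatorname{vol}(K)$ rows, and $|Z|\le\min\{\kappa,\operatorname{vol}(K)\}$. The Woodbury step therefore costs $\tilde O(\operatorname{vol}(K)\kappa^{\omega-1})$, including the inversion. Hence $\mathrm{Solve}_\rho(U,\cdot)$ costs $\tilde O((\rho+1)\operatorname{vol}(U)\kappa^{\omega-1})$.

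The precomputation and the final call $\mathrm{Solve}_r(V(H),B)$ together cost $\tilde O((r+1)^2M\kappa^{\omega-1})$. Finally, the rank of each $X_t$ takes $\tilde O(d_t\kappa^{\omega-1})$ time. ∎

## 4 Conditional Lower Bound for Graphs with General Capacities

The 4-Clique reduction of [AGI+19] spends $n^2$ edges on the adjacency between the flow endpoints and the middle nodes. We instead let nodes stand for tuples of vertices, as in [LVW18]. Their adjacency can then be tested by a sparse threshold gadget in the style of [KT18]. This leaves the whole edge budget for the middle layer.

**Lemma 4.1.** *Fix integers $a\ge2$ and $1\le b\le a$. Detecting a $(3a+b)$-clique in an $N$-vertex graph reduces, in $O(N^{2a})$ time, to two instances of All-Pairs Max-Flow with $O(N^a)$ nodes and $O(N^{a+b})$ edges. This holds for each variant in Theorem 1.3.*

**Proof of Theorem 1.3.** Take $a$ large, and let $b=\max\{1,\lceil(\mu-1)a\rceil\}$ and $K=3a+b$. Pad each instance with a disjoint graph so that $m=\Theta(N^{a+b})$ and $n=\Theta(m^{1/\mu})$.

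Since $\mu a\le a+b\le\mu a+1$, this is possible, and $n=O(N^{a+1})$. Hence $n^2m=O(N^{K+2})$. For large $a$ we have $(K+2)(1-\varepsilon)<K-1$, so an $O((n^2m)^{1-\varepsilon})$-time algorithm contradicts the hypothesis. ∎

**Proof of Lemma 4.1.** We may assume that the input graph has $3a+b$ parts of size $N$, and that we seek a clique with one vertex in each part. Divide the parts into groups $I_s,I_t,J$ of sizes $a$, $a$ and $a+b$. Write $J=J_1\cup J_2$ with $|J_1|=|J_2|=a$.

A *tuple* on a group is a clique with one vertex in each of its parts. A vertex *fits* a tuple if it is adjacent to all vertices of the tuple.

**Directed edge capacities.** Create a *source* for each tuple on $I_s$ and a *sink* for each tuple on $I_t$. Create a *left node* for each tuple on $J_1$ and a *right node* for each tuple on $J_2$. Add hubs $p^*$ and $q^*$, and four hubs $p_v,q_v,p'_v,q'_v$ for each vertex $v$ in the parts of $J$.

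For each source $x$ and sink $y$, the graph $\Gamma_0$ has the following edges of infinite capacity:

- $x\to p^*$ and $q^*\to y$;
- $x\to p_v$ if $v$ fits $x$, and $x\to p'_v$ otherwise;
- $q'_v\to y$ if $v$ fits $y$, and $q_v\to y$ otherwise.

It also has the following edges of finite capacity:

- for each left node $u$, unit edges $p_v\to u$ and $u\to q_v$ for all $v\in u$, and an edge $u\to q^*$ of capacity $a-1$;
- for each right node $w$, unit edges $p'_v\to w$ and $w\to q'_v$ for all $v\in w$, and an edge $p^*\to w$ of capacity $a-1$.

The graph $\Gamma_1$ consists of $\Gamma_0$ and additional *middle* edges of infinite capacity. There is a middle edge $u\to w$ whenever $u$ and $w$ agree on $J_1\cap J_2$ and $u\cup w$ is a clique. Both graphs have the claimed size. Infinite capacities may be replaced by a sufficiently large integer of order $N^a$.

Fix a source $x$ and a sink $y$. Each left or right node can receive a certain *supply* from $x$ and pass a certain *demand* to $y$, independently of the other nodes:

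| | supply | demand |
|---|---|---|
| left node | number of its vertices that fit $x$ | $a-1$, plus the number that do not fit $y$ |
| right node | $a-1$, plus the number that do not fit $x$ | number of its vertices that fit $y$ |

The maximum flow in $\Gamma_0$ is the sum of $\min\{\text{supply},\text{demand}\}$ over these nodes.

Call a node *good* if all its vertices fit both $x$ and $y$. A left node has supply greater than its demand exactly when it is good. A right node has demand greater than its supply exactly when it is good.

If a middle edge joins two good nodes, it gives an augmenting path, so the flow in $\Gamma_1$ is larger than in $\Gamma_0$. Otherwise, put the good left nodes and the right nodes that are not good on the source side of a cut. No middle edge leaves this side, and each node pays the minimum of its supply and demand. So the two flow values are equal.

The desired clique therefore exists if and only if the two flow values differ for some pair $x,y$ whose union is a clique.

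**Directed node capacities.** Subdivide each of the $O(N^a)$ finite-capacity edges, and move its capacity to the new node. Give all other nodes a large polynomial capacity.

**Undirected node capacities.** We combine the classical reduction from disjoint paths to bipartite matching with the scaling trick of [AKT20]. Start from the directed node-capacitated graph, with capacities $c$. Call a node *inner* if it is neither a source nor a sink. Let $\Lambda$ exceed the number of sources and sinks, and give each source and sink capacity $1$.

Replace each inner node $v$ by two adjacent copies $v^+$ and $v^-$, each of capacity $\Lambda c(v)$. Replace the edges as follows:

- an edge $u\to v$ between inner nodes becomes $\{u^+,v^-\}$;
- an edge $x\to v$ from a source becomes $\{x,v^-\}$;
- an edge $u\to y$ to a sink becomes $\{u^+,y\}$.

Add two nodes of sufficiently large capacity. The first is adjacent to all sources and all copies $v^+$. The second is adjacent to all sinks and all copies $v^-$.

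Fix $x$ and $y$, and temporarily delete all other sources and sinks. A set of copies separates $x$ from $y$ exactly when it contains all copies adjacent to $x$ or $y$ and covers every edge between copies.

Such a set contains at least one copy of every inner node. Moreover, the nodes with both copies in the set separate $x$ from $y$ in the directed graph. To see this, consider a directed path $x,v_1,\dots,v_\ell,y$. The set contains $v_1^-$. Whenever it omits $v_i^+$, it contains $v_{i+1}^-$. Finally, it contains $v_\ell^+$. So it contains both copies of some $v_i$.

Conversely, take any directed separator. Choose both copies of each of its nodes, choose $v^-$ for every node still reachable from $x$, and choose $v^+$ for every other inner node. This set satisfies the conditions above.

Hence the undirected minimum cut has value $\Lambda\big(f+\sum_vc(v)\big)$, where $f$ is the directed flow value and the sum is over inner nodes. Restoring the other sources and sinks increases this value by less than $\Lambda$. So $f$ can be recovered by rounding. ∎

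## 5 Open Problems

1. Can the exact single-source values up to $k$ be computed in $m^{1+o(1)}k^{\omega-1}$ time? This would lower the exponent in Theorem 1.2(1) to $2-1/\omega$. Our loss comes from nesting the time expansion $L$ times.
2. Is there a combinatorial $m^{2+o(1)}$-time all-pairs algorithm for directed unit capacities and arbitrary degrees, as asked in [Tra25]? Even in DAGs, network coding pays for a rank computation at each pair.
3. Our algorithms are randomized and return only flow values. Can they be derandomized, or made to report the minimum cuts?
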